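\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\K}{\mathsf K}
\newcommand{\Y}{\mathcal Y}
\newcommand{\eps}{\varepsilon}
\newcommand{\cod}{\operatorname{cod}}
\newcommand{\load}{\operatorname{load}}

\title{Homeomorphs of Two-Dimensional Complexes at the Five-Halves Threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a finite two-dimensional simplicial complex. We prove that every $n$-vertex $3$-graph with at least $C_Xn^{5/2}$ triples contains a homeomorphic copy of $X$. This confirms a conjecture of Keevash, Long, Narayanan and Scott and improves Sankar's bound $O(n^{8/3})$. The order $n^{5/2}$ is already necessary for the sphere.

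The proof is a one-centre construction. We find a system of hexagons in the link of one vertex and fill them with discs that do not need that vertex. To obtain the exact order, we show that every obstruction to making these discs disjoint either admits a shortcut or produces a homeomorph by itself.
\end{abstract}

\maketitle

\section{Introduction}

Brown, Erd\H{o}s and S\'os \cite{BES} showed that $\Theta(n^{5/2})$ triples are needed to force a triangulated sphere in an $n$-vertex $3$-graph. Linial asked what happens for other complexes, and in particular whether there is an analogue of Mader's theorem \cite{Mader} that linearly many edges force a subdivision of any fixed graph. Keevash, Long, Narayanan and Scott \cite{KLNS} proved that $O(n^{14/5})$ triples force a homeomorph of any fixed $2$-complex. They conjectured that $O(n^{5/2})$ triples suffice \cite[Conjecture~1.2]{KLNS}. This was proved for orientable surfaces by Kupavskii, Polyanskii, Tomon and Zakharov \cite{KPTZ}, and for non-orientable surfaces by Sankar \cite{Sankar1}. For general complexes, Sankar \cite{Sankar2} obtained the bound $O(n^{8/3})$.

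The exponent $5/2$ is the limit of what can be true, because of the sphere. It is also the threshold for random $3$-graphs \cite{GW}. At this density one must allow homeomorphs of unbounded size \cite{KLNS}, and the main difficulty is to keep many long discs disjoint.

This paper proves the conjecture. We regard a $3$-graph $H$ as the simplicial complex generated by its triples. A \emph{homeomorph} of $X$ in $H$ is a subcomplex homeomorphic to $X$. A \emph{cherry} is a path with two edges, and a \emph{square} is a cyclic sequence of four distinct vertices. We write $\cod(xy)$ for the number of triples containing $x$ and $y$. Homeomorphs will be assembled from the following objects.

\begin{definition}[Frames and patches]\label{def:frames}
Let $H$ be a $3$-graph.
\begin{enumerate}[label=\textup{(\roman*)}]
\item A \emph{frame} is a two-dimensional cell complex whose $1$-skeleton is a simple graph on a subset of $V(H)$, and whose faces are squares or distinct triples of $H$.
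\item A \emph{patch} for a cycle of length at least $4$ is a frame which is a disc bounded by that cycle, has an interior vertex, and in which every edge not on the cycle has an interior end. It \emph{avoids} $Z$ if no interior vertex lies in $Z$.
\item A \emph{filling} is a patch all of whose faces are triples of $H$.
\end{enumerate}
\end{definition}

If a square face of a frame is replaced by a patch avoiding the vertices of the frame, the result is a frame subdividing the old one. Once every square has been filled in this way, we have a subcomplex of $H$.

\begin{theorem}[Homeomorphs at the five-halves threshold]\label{thm:main}
For every finite simplicial complex $X$ of dimension at most $2$ there is a constant $C_X$ such that every $n$-vertex $3$-graph with at least $C_Xn^{5/2}$ triples contains a homeomorph of $X$.
\end{theorem}

By \cite{BES}, the order of this bound is best possible whenever $X$ contains a sphere.

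The plan comes from Li's one-centre construction of cycle-connected subgraphs \cite{Li}. Li fixes a centre, covers its neighbourhood by $4$-cycles called petals, selects compatible anchors by random sampling, and routes short cycles through the petals. We use this plan one dimension higher. In the link of a centre $w$ we choose a second centre $b$. Three petals at $b$ bound a hexagon, which we call a \emph{corner}, and a suitable system of corners forms the $1$-skeleton of the target. We fill each corner by a strip of $O(\log n)$ squares that bypasses $b$. Each square is then subdivided along a \emph{route} that bypasses $w$. Passing to a link and gluing discs into its $4$-cycles goes back to \cite{KLNS}. Filling a $4$-cycle from a path in two links, inside a random colour class, is due to \cite{KPTZ} and was developed in \cite{Sankar2}.

A square may have only boundedly many disjoint routes, so the routes along a strip may meet. Sections~\ref{sec:free}--\ref{sec:shared} deal with this. Vertices that occur too often with $w$ can be avoided altogether. Those that occur moderately often provide shortcuts in the strip. Those that occur rarely cause only boundedly many conflicts at each vertex of the strip, and Li's sampling step removes these.

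\section{Three auxiliary lemmas}

\subsection{Random anchors}
The first lemma strengthens the admissibility lemmas of \cite{KPTZ,Sankar2} to give an equivalence relation. It uses the exponential shifts of Miller, Peng and Xu \cite{MPX}.

\begin{lemma}[Random anchors]\label{lem:anchors}
For all $M\ge2$ and $\xi>0$ there is $K$ with the following property. Consider finitely many graphs on subsets of an $n$-set $V$, $n\ge3$, whose edges have non-negative weights of total at most $3$. There are an $M$-colouring of $V$ and a partition of the vertex set of each graph into classes such that:
\begin{enumerate}[label=\textup{(\alph*)}]
\item if $x\ne y$ lie in one class, then for every colour not appearing on $x$ or $y$, the graph has an $x$--$y$ path of length between $2$ and $K\log n$ whose interior has that colour;
\item apart from at most $Kn$ edges in each graph, the edges between different classes have total weight at most $\xi$.
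\end{enumerate}
\end{lemma}

\begin{proof}
Colour $V$ uniformly at random. Give each $u\in V$ an independent exponential variable $\theta_u$ of rate $\beta=\xi/(18M)$. Fix one of the graphs and a colour class $U$. Call a possibly trivial path from $u$ to $v$ \emph{admissible} if all its vertices other than $v$ lie in $U$, and let its value be $\theta_u$ minus its length. Let $f(v)>0$ be the largest value of an admissible path ending at $v$. The first vertex of an optimal path is almost surely unique, and we call it the \emph{anchor} of $v$. Note that $f(v)$ does not depend on whether $v\in U$.

Put two vertices in one class if they have the same anchor for every colour. With probability at least $1-1/n$, every $\theta_u$ is at most $2\beta^{-1}\log n$, and then so is the length of every optimal path. If distinct $x,y\notin U$ have the same anchor, the union of their optimal paths contains an $x$--$y$ path with interior in $U$, and does not contain the edge $xy$. This gives (a).

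For an edge $xy$, let $E_{xy}$ be the event $f(y)>f(x)+1$. It implies $y\notin U$. If it occurs and we add $y$ to $U$, then $f(x)$ strictly increases. Every optimal path to $x$ then passes through $y$, and so ends with the edge $yx$. These last events are disjoint for different $y$. Hence $\sum_y\Pr(E_{xy})\le M$. So all but $Mn/\beta$ edges satisfy $\Pr(E_{xy}),\Pr(E_{yx})\le\beta$, and this set of edges does not depend on the colour.

Fix such an edge and condition on $U$. Let $h(u)$ be the least length of an admissible path from $u$ to $x$ or $y$. For every real $z$ we have $\Pr(\theta_u>z+1)\ge e^{-\beta}\Pr(\theta_u>z)$. Condition on the other variables and sum over $u$. It follows that, with probability at least $e^{-\beta}$, the largest of the numbers $\theta_u-h(u)$ exceeds all the others by more than $1$. If this happens and $|f(x)-f(y)|\le1$, then $x$ and $y$ have the same anchor. Thus the edge joins different classes with probability at most $3M\beta$. The expected weight in (b) is at most $\xi/2$, and Markov's inequality completes the proof.
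\end{proof}

\subsection{Short links with distinct tags}
We use the following theorem of Janzer \cite[Theorem~3.1]{Janzer}.

\begin{theorem}[Janzer]\label{thm:janzer}
For integers $k\ge2$ and $\lambda\ge1$ there is $K$ as follows. Suppose an $N$-vertex graph has at least $KN^{1+1/k}$ edges. Suppose a symmetric relation on its edges is such that, for every edge $e$ and vertex $v$, at most $\lambda$ edges at $v$ are related to $e$. Then there is a $2k$-cycle in which no two distinct edges are related.
\end{theorem}

A \emph{system} on an $n$-set $V$ is a finite family of \emph{objects}. Each object $o$ has a set of \emph{members} in $V$ and a non-empty set $T(o)\subseteq V$ of \emph{tags}, disjoint from its members. An \emph{incidence} is an object together with one of its members. The \emph{multiplicity} is the largest number of objects having a given member and a given tag. A \emph{link} of length $r$ is a sequence
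\[
 x_0,o_1,x_1,\dots,o_r,x_r
\]
in which $x_{i-1},x_i$ are members of $o_i$, and all the sets $\{x_i\}$ and $T(o_i)$ are pairwise disjoint. It \emph{avoids} $Z$ if $Z$ contains none of its tags and none of $x_1,\dots,x_{r-1}$.

The sampling in the next proof is borrowed from the analysis of fault-tolerant spanners \cite{BP}.

\begin{lemma}[Linking]\label{lem:linking}
For every $\delta>0$ there is $\ell$ such that the following holds for fixed $\lambda$, large $n$, and all $s\ge1$. Suppose a system has $N$ members in all, multiplicity at most $\mu$, and at most $\lambda$ tags per object. Then one can declare at most
\[
 \mu s^{\lambda+2}n^{\delta/2}N
\]
incidences \emph{exceptional}, so that any two non-exceptional members of an object are joined by a link of length at most $\ell$ avoiding any prescribed set of size at most $s$.
\end{lemma}

\begin{proof}
Take $k\ge\max\{2,4/\delta\}$ and $\ell=2k-1$. Call a pair $e$ of members of an object \emph{bad} if the conclusion fails for some set $Z_e$. Choose a maximal family of bad pairs using pairwise distinct incidences, and declare those incidences exceptional. It remains to bound the size $m$ of the family.

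View the pairs as edges of a multigraph, each carrying the tags of its object. We can greedily keep $m/(2\lambda\mu+1)$ edges so that edges with a common end have disjoint tags. Independently give each element of $V$ the role ``member'' with probability $1/(4s)$, the role ``tag'' with probability $1/(4s)$, and otherwise no role. Retain $e$ if its ends and tags have the corresponding roles and no other element of $Z_e$ has a role. This has probability at least $\frac12(4s)^{-\lambda-2}$.

The retained multigraph has no cycle of length at most $2k$ whose edges have pairwise disjoint tags. Indeed, for an edge $e$ of such a cycle, the other edges would form a link avoiding $Z_e$. In particular there are no parallel edges. By Theorem~\ref{thm:janzer}, only $O(N^{1+1/k})$ edges are retained. The bound follows.
\end{proof}

\subsection{Closing a cherry}
The last lemma is an averaged relative of the fact that every graph has an avoidable vertex \cite{OCF}.

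\begin{lemma}[Closing a cherry]\label{lem:cherry}
For every $t$ there is $K$ as follows. Let $\Phi$ be a graph on at most $n$ vertices, and let $W,B$ be disjoint sets of vertices. Let $\mathcal C$ be a family of more than $K|B|$ edge-disjoint cherries with middles in $W$ and ends in $B$. Suppose no vertex of $B$ is joined by edges of these cherries to all vertices of a $3t$-clique of $\Phi$. Then for some $bwb'\in\mathcal C$ there is a $b$--$b'$ path in $\Phi-w$, of length at most $K\log n$, whose interior contains no neighbour of $w$.
\end{lemma}

\begin{proof}
Let $m=|\mathcal C|$. By Ramsey's theorem, at each $b\in B$ all but $O_t(1)$ of the cherry edges can be arranged in groups of eight whose other ends are independent in $\Phi$. There are at most $m/4$ groups. For large $K$, at least $m/2$ cherries have both edges in groups. These cherries form a multigraph on the groups with average degree at least $4$, so it has a cycle of length $O(\log n)$.

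The cycle gives a closed walk $(v_i)$ in $\Phi$ of length at least $4$, which we extend periodically. If $v_i\in W$, then $v_{i-1}v_iv_{i+1}\in\mathcal C$. If $v_i\in B$, then $v_{i-1}$ and $v_{i+1}$ are distinct and non-adjacent. Choose $i,j$ with $j-i\ge2$ minimal such that $v_i,v_j$ are equal or adjacent. They are not equal, since then $j-i\ge3$ and $v_i,v_{j-1}$ would contradict minimality. So $v_i,\dots,v_j$ is an induced cycle. Some $v_h$ with $i<h<j$ lies in $W$; when $j-i=2$, this is because the middle vertex cannot lie in $B$. The rest of the cycle is the required path for $v_{h-1}v_hv_{h+1}$.
\end{proof}

\section{Normalization and the one-centre configuration}

\subsection{Constants and weights}
Let $\K$ be the complete tripartite $3$-graph with parts of size $t\ge2$. For large $t$, the barycentric subdivision of $X$ is a subcomplex of $\K$. It therefore suffices to find a subdivision of $\K$. Put
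\[
 p=\frac1{100t^5},\qquad \eps=\frac1{80t^6},\qquad \delta=\frac{\eps}{1000t^2},\qquad \Delta=n^{1/2+\delta}.
\]
Take $\ell$ from Lemma~\ref{lem:linking} and put $M=120t^3\ell^3$. Choose $\eta>0$ small in terms of $t$, then $\kappa$ large, and finally $n$ large. We write $o(1)$ for a quantity that is arbitrarily small when $\kappa$ and then $n$ are large enough. Constants in $O(\log n)$ may depend on $\kappa$. Small $n$ can be absorbed into $C_X$.

From now on, suppose that $H$ has at least $10\kappa n^{5/2}$ triples and contains no subdivision of $\K$. Pass to a tripartite subgraph with at least $2/9$ of the triples. Then repeatedly delete all triples containing a pair of codegree less than $D=\kappa\sqrt n$. We may thus assume that $H$ is tripartite, that every non-zero codegree is at least $D$, and that $H$ has $m\ge Dn^2$ triples.

Name the parts $W,B,C$ in any order. Choose a uniformly random triple $wbc$ with $w\in W$, $b\in B$, $c\in C$. Independently choose a uniform $a\in C$ with $wba\in H$ and a uniform $d\in B$ with $wcd\in H$. Then $a,b,c,d$ is a random walk in the link of $w$, and each outcome satisfies
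\begin{equation}\label{eq:law}
 \Pr(w,a,b,c)=\frac1{m\cod(wb)}\le\frac1{\kappa^2n^3},\qquad
 \Pr(w,a,b,c,d)=\frac1{m\cod(wb)\cod(wc)}\le\frac1{mD^2}\le n^{-7/2}.
\end{equation}
The law is symmetric under reversing the walk and exchanging $B$ with $C$. The events $a=c$ and $b=d$ have probability $o(1)$.

For distinct vertices $u,v$ in one part, called \emph{poles}, let $L_{uv}$ be the graph on the other two parts whose edges are the pairs $xy$ with $uxy,vxy\in H$. For each order of the poles, give this edge the \emph{weight} $1/(m\cod(xy))$. The total weight for each part is at most $1$. By \eqref{eq:law}, any set of $O(n^3)$ edges of these graphs has weight $o(1)$, provided the implied constant does not depend on $\kappa$.

\subsection{Basic and flexible squares}
Apply Lemma~\ref{lem:anchors} to the graphs $L_{uv}$, with $\xi$ tending to zero slowly as $\kappa\to\infty$. Call the resulting classes \emph{$1$-classes}. The edges between different $1$-classes have weight $o(1)$.

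A square $(u,x,v,y)$ is \emph{basic} if $x,y$ lie in one $1$-class of $L_{uv}$. Joining $u$ and $v$ to a path from Lemma~\ref{lem:anchors}(a) fills such a square. A square is \emph{flexible} if, for every $Z$ with $|Z|\le\log n$, it has a patch avoiding $Z$ with at most $4\ell$ faces, each a triple or a basic square.

\begin{lemma}[Small frames]\label{lem:small}
No frame subdividing $\K$ has at most $6t^3\ell^2$ faces, each of which is a triple, a basic square or a flexible square.
\end{lemma}

\begin{proof}
Replace the flexible squares by patches one at a time. The new frame has at most $M/5$ faces and at most $4M/5$ vertices. Assign distinct colours, not appearing on these vertices, to its basic squares, and fill each square using its colour. This gives a subdivision of $\K$ in $H$.
\end{proof}

\subsection{Corners}
Sample $(w,b,d)$ as above, and then make the following conditionally independent choices.
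\begin{itemize}
\item Choose $a_1,\dots,a_t$ from the law of $a$ given $(w,b)$.
\item Choose $c_1,\dots,c_{2t}$ from the law of $c$ given $(w,b,d)$.
\item For $j\le t<k$, choose $d_{jk}$ from the law of $d$ given $(w,b,c_j,c_k)$.
\item For all $i,j$, choose $b_{ij}$ from the law of $b$ given $(w,a,c)=(w,a_i,c_j)$.
\end{itemize}
The \emph{corners} are the $t^3$ hexagons
\[
 (a_i,b_{ij},c_j,d_{jk},c_k,b_{ik}),\qquad i,j\le t<k.
\]
Call the configuration \emph{non-degenerate} if $b$ and all the $a_i,c_j,b_{ij},d_{jk}$ are distinct. In that case the corners are the face boundaries of $\K$, with every edge subdivided once.

\begin{lemma}[The random configuration]\label{lem:config}
For each corner, each of the four walks
\[
 (a_i,b,c_j,d_{jk}),\quad(a_i,b,c_k,d_{jk}),\quad(a_i,b_{ij},c_j,d_{jk}),\quad(a_i,b_{ik},c_k,d_{jk})
\]
has, jointly with $w$, the law \eqref{eq:law}. For every function $g$,
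\begin{equation}\label{eq:guess}
 \Pr\bigl(b=g(w,a,c)\bigr)\le\kappa^{-2},\qquad \Pr\bigl(c=g(w,b,d)\bigr)\le\kappa^{-2}.
\end{equation}
The configuration is non-degenerate with probability $1-o(1)$.
\end{lemma}

\begin{proof}
Resampling preserves laws. Also $a$ is independent of $(c,d)$ given $(w,b)$, and $b$ is independent of $d$ given $(w,a,c)$. This proves the first assertion. Summing the first bound in \eqref{eq:law} over at most $n^3$ triples, and using symmetry, gives \eqref{eq:guess}.

By \eqref{eq:guess} and conditional independence, a coincidence involving some $b_{ij}$, or two of the $c_j$, has probability $o(1)$. The same holds for $a_i$, which is uniform among at least $D$ vertices. For $d_{jk}$ it suffices to bound $\Pr(d=g(w,b,c_j,c_k))$. Condition on $(w,b)$. The values of $d$ with probability below $1/(\kappa n)$ contribute at most $1/\kappa$. For every other value,
\[
 \Pr(c_j,c_k,d)=\frac{\Pr(c_j,d)\Pr(c_k,d)}{\Pr(d)}\le\frac{\kappa n}{\cod(wb)^2D^2}.
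\]
Summing over the $\cod(wb)^2$ choices of $c_j,c_k$ gives at most $1/\kappa$.
\end{proof}

Let $b^0,c^0,b^1,\dots,c^s,b^{s+1}$ be distinct vertices other than $a,d$, where $s\ge1$. Draw them along a line, with $a$ above it and $d$ below it. The squares
\begin{equation}\label{eq:strip}
 (a,b^i,c^i,b^{i+1})\quad(0\le i\le s),\qquad (d,c^{i-1},b^i,c^i)\quad(1\le i\le s)
\end{equation}
form a patch for $(a,b^0,c^0,d,c^s,b^{s+1})$. We call it a \emph{strip}, with \emph{rows} $b^i$ and \emph{columns} $c^i$.

\subsection{Removing large degrees}
Call a vertex \emph{rich} in $L_{uv}$ if it lies in at least $n^{4\delta}$ edges $xy$ of $L_{uv}$ with $\cod(xy)\le\Delta$.

\begin{lemma}[Degree bounds]\label{lem:degrees}
For every ordering of the parts, each of the following events has probability less than $\eta$:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\cod(wc)>\Delta$;
\item $\cod(wc)\le\Delta$ and $w$ is rich in $L_{ac}$.
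\end{enumerate}
\end{lemma}

\begin{proof}
Suppose one event has probability at least $\eta$, and call $(w,a,c)$ \emph{marked} when it holds. By Jensen's inequality, all $2t^2$ triples $(w,a_i,c_j)$ are marked with probability at least $\eta^{2t^2}$.

For each $(w,a,d)$, form a system with one object for each $b\ne d$, tagged by $b$. Its members are the $c\ne a$ such that $(w,a,c)$ is marked, $wb$ is an edge inside a $1$-class of $L_{ac}$, and $wc$ is an edge inside a $1$-class of $L_{db}$. Let $N(w,a,d)$ be the number of members. Apply Lemma~\ref{lem:linking} with $s=\log n$.

In case (i), $\sum N(w,a,d)\le nm$, and each incidence has probability at most $1/(mD\Delta)$. In case (ii), there are at most $m\Delta n^{-4\delta}$ marked triples, so $\sum N(w,a,d)\le m\Delta^2n^{-4\delta}$, and each incidence has probability at most $1/(mD^2)$. In both cases the exceptional incidences have total probability $o(1)$.

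By Lemma~\ref{lem:config}, there is a non-degenerate configuration in which all four walks of every corner give non-exceptional incidences. For each corner in turn, take a link from $c_j$ to $c_k$ avoiding all vertices used so far, and add $b_{ij},b_{ik}$ at its ends. Every square of the resulting strip is basic. This contradicts Lemma~\ref{lem:small}.
\end{proof}

Call an edge $xy$ of $L_{uv}$ \emph{regular} if $\cod(xy)\le\Delta$ and neither end is rich. For each part, the other edges have weight at most $5\eta$. Every vertex lies in fewer than $n^{4\delta}$ regular edges of $L_{uv}$.

\section{Free squares}\label{sec:free}

A square is \emph{free} if, for every $Z$ with $|Z|\le\log^5n$, it has a filling with at most $\log^2n$ vertices avoiding $Z$. Our eventual frame will have $O(\log^2n)$ faces, all free. This section supplies free squares.

\subsection{Typical vertices}
We perform the same construction twice, first for $i=1$ and then for $i=2$. Suppose the $i$-classes have been defined. For distinct poles $u,v$, form a system $\mathcal S_i(u,v)$ as follows. For every third pole $q$ in the same part, each non-empty intersection of an $i$-class of $L_{qu}$ with an $i$-class of $L_{qv}$ is an object with the single tag $q$. The multiplicity is $1$. Apply Lemma~\ref{lem:linking} with
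\[
 s=\log n\quad(i=1),\qquad s=n^{8\delta}\quad(i=2).
\]
Each system has at most $n^{1+\delta}$ or $n^{1+25\delta}$ exceptional incidences, respectively. A link $x_0,\dots,x_r$ with tags $q_1,\dots,q_r$ gives a patch for $(u,x_0,v,x_r)$ with faces
\begin{equation}\label{eq:chain}
 (q_j,x_{j-1},u,x_j),\qquad(q_j,x_{j-1},v,x_j)\qquad(1\le j\le r).
\end{equation}
The $2$-classes will refine the $1$-classes, so these faces are basic. Thus $(u,x,v,y)$ is flexible whenever $x,y$ are distinct non-exceptional members of one object.

Put $\tau_1=n^{6\delta}$ and $\tau_2=n^{30\delta}$. Call $x$ \emph{$i$-typical} in $L_{qu}$ if there are at most $\tau_i$ poles $v$ for which $x$ is an exceptional member of an object tagged $q$ in $\mathcal S_i(u,v)$, and the same holds with $q,u$ exchanged. Only $O(n^{3-5\delta})$ triples $(q,u,x)$ are not $i$-typical. The regular edges at these vertices therefore have weight $o(1)$.

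Between the two rounds we define the $2$-classes. Let $L'_{uv}$ be the spanning subgraph of $L_{uv}$ formed by the regular edges whose ends are $1$-typical and lie in one $1$-class. Apply Lemma~\ref{lem:anchors} to these graphs, with a new colouring, and call the classes \emph{$2$-classes}. The edges of the graphs $L'_{uv}$ between different $2$-classes have weight $o(1)$. The paths provided for a $2$-class consist of $1$-typical vertices of a single $1$-class.

\begin{lemma}[Few shared tuples]\label{lem:tuples}
Fix a pole $q$ and a set $T$ of $2t$ vertices. There are fewer than $n^{7\delta}$ poles $u$ for which $T$ consists of $1$-typical vertices of one $1$-class of $L_{qu}$.
\end{lemma}

\begin{proof}
Suppose otherwise. By typicality, we can greedily choose $t+t^2$ such poles so that, for any two of them $u,v$, no vertex of $T$ is exceptional in its object tagged $q$ in $\mathcal S_1(u,v)$. Name the poles $u_i$ and $v_{jk}$, where $i,j\le t<k\le2t$, and write $T=\{x_1,\dots,x_{2t}\}$. The squares $(u_i,x_j,v_{jk},x_k)$ are flexible and form a frame subdividing $\K$. This contradicts Lemma~\ref{lem:small}.
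\end{proof}

\subsection{Heavy pairs}
Let $\load_u(x,y)$ be the number of poles $v$ for which $x,y$ lie in one $2$-class of $L_{uv}$. Two distinct vertices $x,y$ of a $2$-class of $L_{ac}$ form a \emph{heavy} pair if
\[
 \max\{\load_a(x,y),\load_c(x,y)\}\ge n^{31\delta},
\]
and a \emph{light} pair otherwise.

\begin{lemma}[Heavy pairs are free]\label{lem:heavy}
Let $x,y$ be a heavy pair of $2$-typical vertices in $L_{ac}$. For every $Z$ with $|Z|\le\log^6n$, the square $(a,x,c,y)$ has a filling with $O(\log n)$ vertices avoiding $Z$.
\end{lemma}

\begin{proof}
By symmetry, assume $\load_a(x,y)\ge n^{31\delta}$. Call a pair of poles $\{u,v\}$ \emph{blocked} if some $1$-class of $L_{uv}$ contains $2t$ vertices of $Z$ that are $1$-typical. By Lemma~\ref{lem:tuples}, each pole lies in at most $|Z|^{2t}n^{7\delta}\le n^{8\delta}/4$ blocked pairs.

Choose a pole $v\notin Z\cup\{c\}$ counted by $\load_a(x,y)$, such that $\{a,v\}$ is not blocked and $x,y$ are non-exceptional in their object tagged $a$ in $\mathcal S_2(c,v)$. This is possible since only $O(n^{30\delta})$ poles are excluded. Take a link from $x$ to $y$ in that system avoiding $Z$, the vertex $a$, and every pole forming a blocked pair with $c$ or $v$. The faces \eqref{eq:chain}, together with $(a,x,v,y)$, form a patch for $(a,x,c,y)$ avoiding $Z$.

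This patch has at most $2\ell+1$ faces, and their pairs of poles are not blocked. For each face, the path given by the second colouring therefore avoids $Z$ in all but $2t$ of the colours absent from the patch. Since $M\ge2t+4\ell+10$, we can fill the faces using distinct such colours.
\end{proof}

\section{Routes around a centre}\label{sec:routes}

In this section and the next, the poles $a,c$ lie in $C$. We first exclude the obstruction that appears in Lemma~\ref{lem:cherry}.

\begin{lemma}[Few cliques of very heavy pairs]\label{lem:cliques}
Fix $c\in C$. Let $\Sigma$ be a graph on $W$ with at most $n^{3/2+\eps+9\delta}$ edges, each satisfying $\load_c(x,y)\ge n^{1/2-\eps}$. For each $a\ne c$, let $\mathcal Q_a$ be a family of $3t$-cliques of $\Sigma$, with repetitions allowed, each consisting of $2$-typical vertices of one $2$-class of $L_{ac}$. Suppose no vertex lies in more than $n^{4\delta}$ members of $\mathcal Q_a$. Then $\sum_a|\mathcal Q_a|\le n^2$.
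\end{lemma}

\begin{proof}
Say that $a$ \emph{covers} a triangle of $\Sigma$ if its vertices are $2$-typical and lie in one $2$-class of $L_{ac}$. We claim that there is no copy of $\K$ whose triples are triangles $T$ of $\Sigma$ covered by distinct poles $a_T$.

Suppose there is one. For its edges $xy$, choose further distinct poles $a_{xy}$ counted by $\load_c(x,y)$. We require that, for every $T\supset xy$, both $x$ and $y$ are non-exceptional in their object tagged $c$ in $\mathcal S_2(a_T,a_{xy})$. By typicality this excludes only $O(n^{30\delta})$ poles. The squares $(a_T,x,a_{xy},y)$ are then flexible, and the three squares at $a_T$ subdivide $T$. This contradicts Lemma~\ref{lem:small} and proves the claim.

In particular, every $3t$-clique of $\Sigma$ contains a triangle covered by fewer than $t^3$ poles. Now suppose $\sum_a|\mathcal Q_a|>n^2$, and put $R=n^{1/2+2\eps}$. At most $2n^{1-\eps+9\delta}$ vertices have degree greater than $R$ in $\Sigma$, and they meet $o(n^2)$ of the cliques. Discard those cliques. For each $a$, keep a vertex-disjoint subfamily containing at least a proportion $1/(3tn^{4\delta})$ of the rest. From each kept clique take a triangle covered by fewer than $t^3$ poles. We obtain a $3$-graph $\mathcal T$ of at least $n^{2-\eps}$ distinct triangles. Its shadow has maximum degree at most $R$. Each triangle is coloured by a pole covering it, and triangles of the same colour are disjoint.

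Let $r=2t^3$, so that $5\eps r^2=1/4$. Every vertex link of $\mathcal T$ has at most $R$ vertices. By convexity, the number of homomorphisms from $K_{r,r}$ to these links is at least
\[
 nR^{2r}\bigl(n^{1-\eps}/R^2\bigr)^{r^2}=nR^{2r}n^{-1/4}.
\]
Only $O(nR^{2r-1})$ of them are not injective, and the shadow has at most $nR^{2r-1}$ labelled copies of $K_{r,r}$. Some copy therefore lies in $r$ links. Thus $\mathcal T$ contains a complete tripartite $3$-graph with parts of size $r$. Choose $t$ random vertices from each part. The expected number of pairs of equally coloured triples that survive is at most $r^4(t/r)^6<1$. This gives a copy of $\K$ forbidden by the claim.
\end{proof}

\begin{proposition}[Routes]\label{prop:routes}
Let $S\subseteq W\cup B$. For all distinct $a,c\in C$ and all $w\in W$, one can choose a possibly empty set $N(a,c,w)\subseteq S$ of neighbours of $w$ in $L_{ac}$, and a path, called a \emph{route}, between any two of its elements, so that the following hold. Write $\Lambda(a,c,w)$ for the set of interior vertices of these routes, and call its elements \emph{labels}.
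\begin{enumerate}[label=\textup{(R\arabic*)}]
\item Each route has length $O(\log n)$ and lies in $S\setminus\{w\}$. Its vertices and $w$ are $2$-typical and lie in one $2$-class of $L_{ac}$. Its consecutive vertices form heavy pairs.
\item $\Lambda(a,c,w)$ is disjoint from $N(a,c',w)$ for every $c'$.
\item $|N(a,c,w)|\le n^{4\delta}$ and $|\Lambda(a,c,w)|\le n^{9\delta}$.
\item Fix $c$ and $z$. The relation $z\in\Lambda(a,c,w)$ holds for at most $2n^{1/2-\eps}$ values of $a$ when $w$ is given, and for at most $2n^{14\delta}$ values of $w$ when $a$ is given.
\item $\Pr\bigl(w,b\in S,\ b\notin N(a,c,w)\bigr)\le5\eta+o(1)$.
\end{enumerate}
\end{proposition}

\begin{proof}
We process the ordered pairs $(a,c)$ one at a time. When $(a,c)$ is reached, call a pair $\{w,z\}\subseteq W$ \emph{saturated for $c$} if, in one of its two orders, $z\in\Lambda(a',c,w)$ for at least $n^{1/2-\eps}$ earlier poles $a'$. Such a pair has $\load_c(w,z)\ge n^{1/2-\eps}$.

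Define a graph $\Phi$ on the vertices of $S$ that are $2$-typical in $L_{ac}$. Two vertices of one $2$-class are adjacent if they form a saturated pair, or if they form a heavy pair with one vertex in each of $W$ and $B$. All edges of $\Phi$ are heavy pairs. Let $G\subseteq\Phi$ consist of the edges $wb$ of $L'_{ac}$ that belong to $\Phi$ and satisfy $\load_a(w,b)\ge n^{31\delta}$. Then $G$ has maximum degree at most $n^{4\delta}$.

\smallskip
\noindent\emph{Removing cliques.}
Delete from $G$ a maximal family of edge-disjoint stars, each with centre in $B$ and with $3t$ leaves forming a clique of $\Phi$.

\smallskip
\noindent\emph{Serving centres.}
We now serve vertices of $W$ one at a time. A vertex is \emph{congested} once it is a label of at least $n^{14\delta}$ centres served for this pair $(a,c)$. Let $\Phi'$ be $\Phi$ without the congested vertices. Let $G'$ consist of the edges of $G$ in $\Phi'$ whose end in $W$ is unserved. Stop if $G'$ has weight at most $1/(\kappa n^2)$.

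Otherwise, take a maximal family of edge-disjoint cherries of $G'$, with middles in $W$, that have no path in $\Phi'$ as in Lemma~\ref{lem:cherry}. By that lemma the family has at most $Kn$ members, where $K=K(t)$. Its edges carry at most a proportion $2K/\kappa$ of the weight of $G'$. So at some non-isolated $w\in W$ they carry at most this proportion of the weight of the edges of $G'$ at $w$. Serve this $w$, and let $N(a,c,w)$ consist of its neighbours along the other edges of $G'$. By maximality, any two of them are joined in $\Phi'-w$ by a path of length at most $K\log n$ whose interior contains no $\Phi$-neighbour of $w$. These paths are the routes. Unserved centres receive the empty set.

\smallskip
\noindent\emph{Verification.}
Properties (R1) and (R3) are immediate. A label of $w$ is not adjacent to $w$ in $\Phi$. Hence a label in $B$ forms a light pair with $w$. This gives (R2), since every $b\in N(a,c',w)$ has $\load_a(w,b)\ge n^{31\delta}$. A label in $W$ is unsaturated with $w$ when it is used, and no congested vertex is used. These facts give (R4).

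For (R5) we add up the lost weight among edges with both ends in $S$. Irregular edges contribute at most $5\eta$. Edges between classes, and regular edges at atypical vertices, contribute $o(1)$. Edges inside a $2$-class with $\load_a(w,b)<n^{31\delta}$ contribute at most $n^{31\delta}/D$. For each $(a,c)$, at most $n^{1-5\delta}$ vertices become congested, and they meet at most $n^{1-\delta}$ edges of $G$. The remaining losses from serving centres total at most $(2K+1)/\kappa$.

Finally, by (R3), at most $n^{2+9\delta}/n^{1/2-\eps}$ pairs are ever saturated for a given $c$. Apply Lemma~\ref{lem:cliques} to these pairs and to the leaf sets of the deleted stars. It shows that at most $n^3$ stars are deleted altogether, so their edges have weight $o(1)$.
\end{proof}

\section{Shared labels}\label{sec:shared}

Fix $S$ and the routes of Proposition~\ref{prop:routes}. Call $z\in\Lambda(a,c,w)$ heavy or light according to the type of the pair $w,z$ in $L_{ac}$. Our aim is the following statement.

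\begin{proposition}[Shortcuts]\label{prop:shortcuts}
There are sets $Y(w,c,d)\subseteq C$, each of size less than $t$, and a set of \emph{clean} quadruples $(w,a,c,d)$, such that
\[
 \Pr\bigl(b\in N(a,c,w),\ (w,a,c,d)\text{ is not clean}\bigr)\le2\eta+o(1)
\]
and the following holds. Suppose that $(w,a,c,d)$ and $(w,a,c',d)$ are clean, where $c\ne c'$, $c'\notin Y(w,c,d)$ and $c\notin Y(w,c',d)$. Then the square $(z,c,d,c')$ is free for every $z\ne d$ in $\Lambda(a,c,w)\cap\Lambda(a,c',w)$.
\end{proposition}

\subsection{Two preliminary structures}
For $z\in W\cup B$ and $d\in B\setminus\{z\}$, define a system $\mathcal R(z,d)$. Its objects are the pairs $(w,a)$, tagged by $w$ and $a$. The members of $(w,a)$ are the $c$ with $wcd\in H$ and $z\in\Lambda(a,c,w)$. By (R4) the multiplicity is at most $2n^{1/2-\eps}$. Hence Lemma~\ref{lem:linking}, with $s=\log^5n$, gives at most
\begin{equation}\label{eq:exceptional}
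 n^{7/2-\eps+\delta}
\end{equation}
exceptional incidences in all these systems together. The same is true if we first restrict the memberships.

A link $c^0,\dots,c^r$ through objects $(w_j,a_j)$ gives a patch for $(z,c^0,d,c^r)$. To see it, join each $c^j$ to $z$ and $d$, and divide the square $(z,c^{j-1},d,c^j)$ by the path $z\,a_j\,w_j\,d$. The faces are
\begin{equation}\label{eq:shortcut}
 (a_j,w_j,c^{j-1},z),\quad(a_j,w_j,c^j,z),\quad w_jc^{j-1}d,\quad w_jc^jd\qquad(1\le j\le r).
\end{equation}
By (R1), they are basic squares and triples.

Next, for $c\in C$, let $\Y_c$ be the set of triples $(w,d,c')$ such that $c'\ne c$, both $wdc$ and $wdc'$ lie in $H$, and $\cod(wc),\cod(dc)\le\Delta$.

\begin{lemma}[Few twins]\label{lem:twins}
There is a partition $\Y_c=\Y_c^0\cup\Y_c^1\cup\Y_c^2$ such that each pair $(w,d)$ lies in fewer than $t$ triples of $\Y_c^0$, each pair $(w,c')$ lies in fewer than $n^{1/2-\eps}$ triples of $\Y_c^1$, and each pair $(d,c')$ lies in fewer than $n^{1/2-\eps}$ triples of $\Y_c^2$.
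\end{lemma}

\begin{proof}
Whenever a pair lies in a positive number of remaining triples that is below its threshold, move all those triples to the corresponding part. Suppose this process stops with some triples left. Let $y(e)\ge t$ count the remaining triples on a pair $e=wd$ that still occurs. Let $N_v$ count the vertices $c'$ occurring with $v\in W\cup B$. Each $v$ lies in at most $\Delta$ pairs $e$, so H\"older's inequality gives
\[
 N_v^t\le\Bigl(n^{\eps-1/2}\sum_{e\ni v}y(e)\Bigr)^t\le n^{-1/4}\sum_{e\ni v}y(e)^t.
\]
For a $t$-set $T\subseteq C$, consider the graph of pairs $e$ occurring with every element of $T$. Summed over $T$, these graphs have at least $t^{-t}\sum_ey(e)^t$ edges and at most $2n^{-1/4}\sum_ey(e)^t$ non-isolated vertices. One of them therefore contains a subdivision of $K_{t,t}$, by Mader's theorem that sufficiently large average degree forces such a subdivision \cite{Mader}. Its join with $T$ is a subdivision of $\K$ in $H$, a contradiction.
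\end{proof}

\subsection{Light labels}
A \emph{witness of kind $i$} for $(w,a,c,d)$ is a pair $(z,c')$ such that $z\ne d$ is a light label in $\Lambda(a,c,w)$, also $z\in\Lambda(a,c',w)$, and $(w,d,c')\in\Y_c^i$. Lightness has two consequences. Given $(z,w,a)$, there are fewer than $n^{31\delta}$ possibilities for each of $c$ and $c'$. Given $(z,w,c)$, there are fewer than $n^{31\delta}$ possibilities for $a$.

\begin{lemma}[Few witnesses of the second kind]\label{lem:light}
At most $n^{7/2-5\delta}$ quadruples have a witness of kind $2$.
\end{lemma}

\begin{proof}
Suppose otherwise, and choose one witness for each such quadruple. This gives a set of tuples $(w,a,c,d,z,c')$. We will use $t$ values of $z$ as one part of $\K$.

\smallskip
\noindent\emph{Two deletions.}
Delete a tuple if $c$ or $c'$ is an exceptional member of $(w,a)$ in $\mathcal R(z,d)$. By \eqref{eq:exceptional}, at most $2n^{7/2-\eps+32\delta}$ tuples are deleted. For every remaining tuple, $(z,c,d,c')$ is flexible by \eqref{eq:shortcut}.

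For each $(z,d)$, form another system. It has one object for each $c$, tagged by $c$, whose members are the $c'$ occurring with $(z,d,c)$ in a remaining tuple. Apply Lemma~\ref{lem:linking} with $s=\log n$, and delete the tuples that give exceptional incidences. A given $(z,d,c,c')$ occurs with fewer than $n^{1/2-\eps}$ values of $w$, by the definition of $\Y_c^2$. So at most $n^{7/2-\eps+32\delta}$ tuples are deleted.

At least $n^{7/2-6\delta}$ tuples remain, and they have the following property.
\begin{itemize}
\item[$(*)$] If distinct $c',c''$ occur with the same $(z,d,c)$, then $(z,c',d,c'')$ has a patch of at most $2\ell$ flexible squares avoiding any given set of size at most $\log n$.
\end{itemize}
Indeed, take a link from $c'$ to $c''$ in the last system, and join its members and tags to both $z$ and $d$.

\smallskip
\noindent\emph{Choosing the apexes.}
Fix a vertex $c$ occurring in at least $n^{5/2-6\delta}$ tuples. For each $(z,w)$, keep only the most frequent pair $(a,c')$, and write $c'=\varphi(z,w)$. At least $n^{5/2-68\delta}$ triples $(z,w,d)$ remain, and they involve at most $n\Delta$ pairs $wd$. By convexity, some $t^2$ distinct vertices $z$ have at least $n^{3/2-70t^2\delta}$ pairs $wd$ in common.

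Among any $t^2$ values, some $t$ are equal or some $t$ are distinct. By the pigeonhole principle, we obtain $z_1,\dots,z_t$ and a set $E$ of at least $n^{3/2-\eps/10}$ common pairs $wd$ with one of two properties. Either $\varphi(z_1,w),\dots,\varphi(z_t,w)$ are equal for every $wd\in E$, or they are distinct for every $wd\in E$. For given $i,d,c'$, fewer than $n^{1/2-\eps}$ pairs $wd\in E$ have $\varphi(z_i,w)=c'$. No $z_i$ is an end of a pair in $E$. In both cases below we apply Lemma~\ref{lem:linking} with $s=\log n$.

\smallskip
\noindent\emph{Equal values.}
Take one object for each $d$, tagged by $d$, whose members are the vertices $\varphi(z_1,w)$ with $wd\in E$. There are at least $n^{1+\eps/2}$ incidences, of which at most $n^{1+\delta}$ are exceptional. So some object has $2t$ non-exceptional members. Linking them greedily gives a subdivision of $K_{t,t}$ whose paths are links. For every step $x,d,y$ of these links and every $i$, add the square $(z_i,x,d,y)$. These squares form a frame subdividing $\K$. Replacing them by patches from $(*)$ contradicts Lemma~\ref{lem:small}.

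\smallskip
\noindent\emph{Distinct values.}
Take one object for each $w$ occurring in $E$, tagged by $w,\varphi(z_1,w),\dots,\varphi(z_t,w)$, whose members are the $d$ with $wd\in E$. The multiplicity is at most $tn^{1/2-\eps}$, so at most $n^{3/2-\eps+\delta}$ incidences are exceptional. Some object has $2t$ non-exceptional members $d_1,\dots,d_{2t}$. Greedily link $d_j$ to $d_k$ for all $j\le t<k$, each time avoiding all members and tags already used. By starting one further link at each $d_j$, also obtain objects $w_j^*\ni d_j$ with new, pairwise disjoint sets of tags.

Join $z_i$ to $d_j$ by the path $z_i\,\varphi(z_i,w_j^*)\,d_j$. Suppose the link from $d_j$ to $d_k$ is $d^0,w^1,d^1,\dots,w^r,d^r$. Put $w^0=w_j^*$, $w^{r+1}=w_k^*$ and $\varphi^h=\varphi(z_i,w^h)$. Take the triples $\varphi^hd^{h-1}w^h$ and $\varphi^hw^hd^h$ for $1\le h\le r$, and the squares $(z_i,\varphi^h,d^h,\varphi^{h+1})$ for $0\le h\le r$. They form a disc bounded by the link and the two paths from $z_i$. These discs form a frame subdividing $\K$. Again $(*)$ contradicts Lemma~\ref{lem:small}.
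\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:shortcuts}]
Let $Y(w,c,d)=\{c':(w,d,c')\in\Y_c^0\}$. Let $\mathcal R'(z,d)$ be obtained from $\mathcal R(z,d)$ by keeping $c$ as a member of $(w,a)$ only when $z$ is a heavy label in $\Lambda(a,c,w)$. Apply Lemma~\ref{lem:linking} to it with $s=\log^5n$. Call $(w,a,c,d)$ clean if:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $wcd\in H$ and $\cod(wc),\cod(dc)\le\Delta$;
\item it has no witness of kind $1$ or $2$;
\item $c$ is not an exceptional member of $(w,a)$ in any system $\mathcal R'(z,d)$.
\end{enumerate}

Condition (i) fails with probability at most $2\eta$. At most $n^3\cdot n^{9\delta}\cdot n^{31\delta}\cdot n^{1/2-\eps}$ quadruples have a witness of kind $1$. By Lemma~\ref{lem:light} and \eqref{eq:exceptional}, only $O(n^{7/2-5\delta})$ quadruples therefore fail (ii) or (iii). By (R3) and \eqref{eq:law}, each contributes at most $n^{4\delta-7/2}$ to the probability in the proposition. This proves the estimate.

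Now let $c,c',z$ be as in the statement. If $z$ were light in $\Lambda(a,c,w)$, then $(z,c')$ would be a witness. It would have kind $0$, giving $c'\in Y(w,c,d)$. So $z$ is heavy for $c$, and likewise for $c'$. Hence $c,c'$ are non-exceptional members of $(w,a)$ in $\mathcal R'(z,d)$. Given $Z$ with $|Z|\le\log^5n$, take a link between them avoiding $Z$. Lemma~\ref{lem:heavy} fills the boundedly many squares in \eqref{eq:shortcut} one at a time, avoiding $Z$ and all earlier vertices. Thus $(z,c,d,c')$ is free.
\end{proof}

\section{Filling the corners}

Let $U$ contain each vertex of $H$ independently with probability $p$. Call a corner \emph{fillable in $U$} if it has a patch consisting of $O(\log^2n)$ free squares, with all interior vertices in $U\setminus\{w,b\}$.

\begin{lemma}[Most corners are fillable]\label{lem:corners}
For each corner, the probability that the configuration is non-degenerate and the corner is not fillable in $U$ is $O(\eta p^{-6})+o(1)$, where the implied constant is absolute.
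\end{lemma}

\begin{proof}
\emph{Separating the two sides.}
Split $U\cap W$ uniformly at random into $W_1$ and $W_2$. Independently add vertices of $W\setminus U$ to a set $W_0$, so that each vertex of $W$ belongs to $W_0$ with probability $pn^{-10\delta}$. Put
\[
 S=W_0\cup W_1\cup(U\cap B),\qquad S'=W_0\cup W_2\cup(U\cap C).
\]
Apply Propositions~\ref{prop:routes} and~\ref{prop:shortcuts} to $S$. Apply them also to $S'$ with $B$ and $C$ exchanged, and denote the resulting sets by $N',\Lambda',Y'$. From now on we condition on $w\in W_0$. This does not affect whether a corner is fillable.

For given $(w,a,d)$, let $\Gamma$ be the bipartite graph of pairs $bc$ such that:
\begin{itemize}
\item $b\in N(a,c,w)$ and $c\in N'(d,b,w)$;
\item $(w,a,c,d)$ and $(w,d,b,a)$ are clean for $S$ and $S'$, respectively;
\item $\Lambda(a,c,w)$ and $\Lambda'(d,b,w)$ are disjoint from $W_0$.
\end{itemize}
For the law of $S$, conditioning on $w\in W_0$ is the same as conditioning on $w\in S$, an event of probability at least $p/2$. Given $S$, every other vertex of $S\cap W$ lies in $W_0$ with probability at most $2n^{-10\delta}$. The same holds for $S'$. So (R3), (R5) and Proposition~\ref{prop:shortcuts} show that the random walk satisfies
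\begin{equation}\label{eq:gamma}
 \Pr(b,c\in U,\ bc\notin\Gamma)=O(\eta/p)+o(1).
\end{equation}

\smallskip
\noindent\emph{Removing conflicts.}
Direct a \emph{conflict} from each column $c$ of $\Gamma$ to the elements of $Y(w,c,d)$, and from each row $b$ to the elements of $Y'(w,b,a)$. Every vertex has fewer than $t$ outgoing conflicts. Consider cherries $cbc'$ in $\Gamma$ with no conflict between $c$ and $c'$. Call such a cherry \emph{closed} if $\Gamma-b$ has a $c$--$c'$ path of length at most $K\log n$ with no conflicts among its vertices, where $K$ is from Lemma~\ref{lem:cherry}.

Take a maximal edge-disjoint family of these cherries that are not closed, and let $F$ be its set of edges. As in Li's hitting lemma \cite{Li}, select each vertex with probability $1/(6t)$, and keep it if none of its outgoing conflicts leads to a selected vertex. The kept set has no conflicts. Each cherry of the family is kept with probability at least $\frac12(6t)^{-3}$. By Lemma~\ref{lem:cherry}, at most $K\cod(wd)$ of them can be kept. Hence $|F|=O_t(\cod(wd))$. Summing over $(w,a,d)$ and using \eqref{eq:law} gives
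\begin{equation}\label{eq:F}
 \Pr(bc\in F)=O_t(n/D^2)=o(1).
\end{equation}
For every closed cherry, fix a shortest path with the stated properties. This path is induced in $\Gamma$.

\smallskip
\noindent\emph{Finding a strip.}
Consider the given corner, and write $a=a_i$ and $d=d_{jk}$. Let $I$ be the event that $b,c_j,c_k,b_{ij},b_{ik}\in U$ and $a,d\notin U$. We claim that, outside an event of probability $O(\eta/p)+o(1)$, non-degeneracy and $I$ imply the following:
\begin{itemize}
\item the four edges $bc_j$, $bc_k$, $b_{ij}c_j$, $b_{ik}c_k$ lie in $\Gamma-F$;
\item the cherry $c_jbc_k$ is closed, and its path $Q$ contains neither $b_{ij}$ nor $b_{ik}$.
\end{itemize}
The first assertion follows from Lemma~\ref{lem:config}, \eqref{eq:gamma} and \eqref{eq:F}. The tuple $(w,b,c_j,c_k,d_{jk})$ has the same law as before $d$ was resampled, so \eqref{eq:guess} bounds the probability of a conflict between $c_j$ and $c_k$ by $2t\kappa^{-2}$. If there is no conflict, the cherry is closed by the maximality of the family defining $F$. Since $Q$ is induced, $b_{ij}$ can lie on it only as its second vertex. Given $(w,a,c_j)$, the vertex $b_{ij}$ is independent of the data determining $Q$. So this has probability at most $\kappa^{-2}$ by \eqref{eq:guess}, and the same applies to $b_{ik}$. The claim follows.

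We thus have a path $b^0,c^0,b^1,\dots,c^s,b^{s+1}$ in $\Gamma-b$ from $b^0=b_{ij}$ to $b^{s+1}=b_{ik}$, with $c^0=c_j$ and $c^s=c_k$. It gives a strip \eqref{eq:strip}. Let $P_h$ be the route from $b^h$ to $b^{h+1}$ belonging to $(a,c^h,w)$. Let $R_h$ be the route from $c^{h-1}$ to $c^h$ belonging to $(d,b^h,w)$.

The labels of the $P_h$ lie in $W_1\cup(U\cap B)$, and those of the $R_h$ lie in $W_2\cup(U\cap C)$. By (R2), no label is a row or column of $\Gamma$ incident with an edge. In particular, no label equals $b$ or a vertex of the strip. So the only possible repetitions are among the labels of the $P_h$, or among those of the $R_h$.

\smallskip
\noindent\emph{Taking shortcuts.}
Concatenate $P_0,\dots,P_s$, and mark each edge of $P_h$ with $c^h$. While a vertex is repeated, delete the part of the walk between two of its occurrences. We obtain a path $P$ from $b^0$ to $b^{s+1}$ whose marks occur in their original order, beginning with $c^0$ and ending with $c^s$. Two consecutive distinct marks $c^g,c^h$ meet either at the row $b^h$, with $h=g+1$, or at a common label $z$. In the second case $(d,c^g,z,c^h)$ is free by Proposition~\ref{prop:shortcuts}.

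Join $c^g$ to $c^h$ by $R_h$, with its edges marked $b^h$, in the first case. Join them by a single edge marked $z$ in the second case. This gives a walk from $c^0$ to $c^s$. Delete its loops in the same way, obtaining a path $R$. Two consecutive distinct marks on $R$ meet either at a column, or at a common label $y$ of two rows $b^g,b^h$. In the second case $(a,b^g,y,b^h)$ is free, again by Proposition~\ref{prop:shortcuts}.

Let $x_1,\dots,x_r$ be the distinct marks on $R$ in order, and let $y_1,\dots,y_{r-1}$ be the vertices where they change. Put $x_0=b^0$, $x_{r+1}=b^{s+1}$, $y_0=c^0$ and $y_r=c^s$. The sequence $x_0,y_0,x_1,\dots,y_r,x_{r+1}$ defines a strip for the same corner. Each of its squares is free, or carries a subpath of a route joining two of its opposite vertices. In the latter case, join every vertex of that subpath to the two poles of the square. This divides it into squares that are free by (R1) and Lemma~\ref{lem:heavy}.

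The paths $P$ and $R$ are disjoint and avoid $a,d,w,b$. We have therefore built a patch with $O(\log^2n)$ free faces and interior in $U\setminus\{w,b\}$.

Finally, given a non-degenerate configuration, the event $I$ has probability $p^5(1-p)^2$. It is independent of whether the corner is fillable, because it concerns only $b$ and the boundary vertices. Dividing by this probability proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose the random configuration. Independently choose $t^3$ pairwise disjoint random sets, one for each corner, each distributed as $U$. The corners have at most $6t^2$ vertices, so the probability that one of these lies in one of the sets is at most $6t^5p<1/2$.

By Lemmas~\ref{lem:config} and~\ref{lem:corners} and the choices of $\eta$ and $\kappa$, the following hold together with positive probability. The configuration is non-degenerate, its corners avoid all the sets, and every corner is fillable in its own set. The resulting patches form a frame subdividing $\K$ with $O(\log^2n)$ faces, all free.

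Fill these faces one at a time, avoiding all earlier vertices. Only $O(\log^4n)$ vertices are ever used, so the process can be completed. This gives a subdivision of $\K$ in $H$, contrary to our assumption.
\end{proof}

\section{Concluding remarks}

Together with \cite{BES}, Theorem~\ref{thm:main} shows that the extremal number for homeomorphs of the complete $3$-graph on $k$ vertices is $\Theta_k(n^{5/2})$ for every $k\ge4$. This is the two-dimensional analogue of Mader's theorem. Our constant grows rapidly with $k$, and its correct order remains open.

The argument is specific to dimension two, where a disc can be swept out by a path and an obstacle can be bypassed by finding a cycle. In higher dimensions, Long, Narayanan and Yap \cite{LNY} proved that universal exponents exist, but the method above does not determine them.

\end{document}
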